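\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defin}[theo]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\ab}{\bar a}
\newcommand{\bb}{\bar b}
\newcommand{\cb}{\bar c}
\newcommand{\Mb}{\bar M}
\newcommand{\mm}{\mathbf m}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\ls}{\lesssim}
\newcommand{\pl}{\preccurlyeq}

\title{Thermalization near vacuum for the Landau equation in finite regularity,\\
and stability of vacuum at $\gamma=-2$}
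\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the inhomogeneous Landau equation near vacuum for $\gamma\in[-3,-2]$. X.~Li recently
constructed global solutions for a class of data that are analytic in velocity and Gaussian in
space, and asked whether finite regularity suffices. We show that it does. In the whole range,
including the Coulomb case, we need only finitely many polynomially decaying derivatives and a lower
bound on the velocity marginal $\int f_0\dd x$. The solution scatters to a profile with Maxwellian
fibers, at the sharp rate in every $L^q$, $1\le q\le\infty$. At $\gamma=-2$ we also remove the lower
bound: all nonnegative data that are small in a weighted $C^N$ norm give global solutions, and these
thermalize. For $\gamma<-2$ the necessity of the lower bound remains open.
\end{abstract}

\section{Introduction}

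\subsection{The Landau equation near vacuum}

We study the Cauchy problem on $\R^3_x\times\R^3_v$ for
\begin{equation}\label{eq:landau}
\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad f(0)=f_0\ge0,
\end{equation}
where
\[
Q(F,G)=\nabla_v\cdot\int a(v-v_*)\big(F(v_*)\nabla G(v)-G(v)\nabla F(v_*)\big)\dd v_*,\qquad
a(\zeta)=|\zeta|^{\gamma}\big(|\zeta|^2I-\zeta\otimes\zeta\big).
\]
Throughout, $\gamma\in[-3,-2]$. The value $\gamma=-3$ is the Coulomb interaction.

The problem of the stability of vacuum asks whether small localized data give global solutions. For
the Boltzmann equation with cutoff it goes back to Illner and Shinbrot \cite{IS}. For
\eqref{eq:landau} it was solved by Luk \cite{Luk} for $-2<\gamma<0$ and by Chaturvedi \cite{Ch} for
hard potentials. In those cases the solution stays close to free transport.

\subsection{The collision clock and the leaves}

In the variables $\xi=x/t$ and $z=x-tv$, equation \eqref{eq:landau} becomes
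\begin{equation}\label{eq:leaf}
\cT H=\kappa(t)\,Q(H,H),\qquad \cT:=\partial_t-t^{-2}z\cdot\nabla_\xi,\qquad\kappa(t):=t^{-3-\gamma},
\end{equation}
with $Q$ acting in $z$. Following Li \cite{Li}, we call $H(t,\xi,\cdot)$ a \emph{leaf} and
$\tau(t)=\int_1^t\kappa$ the \emph{collision clock}. For $\gamma\le-2$ the clock is unbounded, while
the transport has an integrable coefficient. A leaf of mass $\rho$ therefore follows the nonlinear
homogeneous flow, and it becomes Maxwellian when $\rho\tau\gg1$, however small the data are.

Li \cite{Li} proved this for data $\eps\rho_0(v)F_0(x,v)$. There $\rho_0\simeq\jap v^{-p}$, $p\ge4$,
is analytic in a strip, and $F_0(\cdot,v)$ is an analytic perturbation of a fixed isotropic
Gaussian, of unit mass. To our knowledge this is the only earlier global nonlinear result near
vacuum for $\gamma\le-2$. Finite regularity, and convergence in norms stronger than $L^1$, are left
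open there.

\subsection{Main result}

\begin{theo}[Informal version of Theorems~\ref{thm:main} and~\ref{thm:end}]
Let $p>3$. Let $f_0\ge0$, and suppose that finitely many derivatives of $f_0$ are
$O(\eps\jap x^{-K}\jap v^{-p})$, with $K$ large and $\eps$ small.
\begin{enumerate}[label=(\roman*)]
\item If $\gamma=-2$, the solution is global, and it scatters to a profile whose fibers are
Maxwellians or zero.
\item If $\gamma\in[-3,-2]$ and $\int f_0\dd x\gtrsim\eps\jap v^{-p}$, the same is true. The $L^q$
distance to the scattering state is then $O\big(\eps(1+\eps\tau(t))^{-1+3/(pq)}\big)$ for
$1\le q\le\infty$, and this is sharp.
\end{enumerate}
\end{theo}

\subsection{Strategy of the proof}

\emph{One leaf.} On a fixed leaf we treat the transport as a force. Proposition~\ref{prop:relax}
shows that a weakly forced homogeneous trajectory with large data relaxes, with constants that are
polynomial in the size and the degeneracy of the data. It rests on an approximate form of the
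monotonicity of the Fisher information \cite{GS} that tolerates zeros of the solution.

\emph{The top derivatives.} Two natural energies fail, as explained in \cite{Li}. Hypodissipative
norms that are nonlocal in $z$ lose a derivative under $\cT$. The weight $1/M$, with $M$ the local
Maxwellian, loses a factor $|z|^3$. We use instead the weight
\[
\frac1{M+w},\qquad w=\text{a polynomial tail of height }(1+\rho\tau)^{-2}.
\]
It is local, so no derivative is lost. The cubic term survives only where $M\gtrsim w$, that is, for
$|z|^2\ls\log t$, where it is harmless. The tail perturbs the symmetry of the linearized operator
only by an amount that is integrable in the clock of the leaf.

\emph{The endpoint.} At $\gamma=-2$ the derivatives grow like a small power of $t$. A leaf of mass
$\rho$ then has degeneracy at most $\rho^{-\delta}$ when we start to follow it, and the polynomial
constants of Proposition~\ref{prop:relax} are enough to close the argument.

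\subsection{Further comments and related work}

The leaf picture, the local leaf Maxwellian, the uniformly local energies and the damping in the
leaf clock come from \cite{Li}. We use none of its theorems. The commuting vector fields are those of
\cite{Luk}. Our weight is related to the decomposition of Caflisch \cite{Caf} into a Gaussian part
and a polynomial part; see also \cite{DL}, and \cite{CM} for polynomial weights. The entropy method
with slowly growing bounds is due to Toscani and Villani \cite{TV}, and our moment estimate follows
the idea of \cite{CDH}. Chaturvedi and Luk \cite{CL} prove linear stability of traveling Maxwellians
for $\gamma=-3$. For local theory and continuation criteria see \cite{HST,GHS}.

\emph{What is not proved.} The natural conjecture is that (i) holds for all $\gamma\in[-3,-2]$. We do
not prove it. For $\gamma<-2$ our data exclude compact support and Gaussian decay in $v$. The lower
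bound is needed because the growth factor of the $\xi$-derivatives in Section~\ref{sec:energy} is not
polynomial in the degeneracy of a leaf. Also, our conclusions are in polynomial weights, like our
hypotheses. We do not recover the analytic, Gaussian and stretched exponential bounds that \cite{Li}
obtains for its special data.

\subsection{Structure of the paper}

Section~\ref{sec:setting} states the results, and Section~\ref{sec:local} contains the local theory.
Section~\ref{sec:hom} treats one leaf. Section~\ref{sec:energy} proves the energy estimate, which
closes the bootstrap in Section~\ref{sec:boot}. The theorems are proved in Section~\ref{sec:proofs}.

\section{Setting, data class and main results}\label{sec:setting}

\subsection{The collision operator}

Let $b=\nabla\cdot a=-2|\zeta|^\gamma\zeta$ and $c=\nabla\cdot b$. Thus $c=-2(\gamma+3)|\zeta|^\gamma$
for $\gamma>-3$, and $c=-8\pi\delta_0$ for $\gamma=-3$. With $\ab[F]=a*F$, $\bb[F]=b*F$ and
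$\cb[F]=c*F$,
\[
Q(F,G)=\nabla\cdot\mathcal B(F,G)=\ab[F]:\nabla^2G-\cb[F]G,\qquad\mathcal B(F,G):=\ab[F]\nabla G-\bb[F]G .
\]
We write $\mm[F]=\int F\,(1,z,|z|^2)\dd z$, and $M_F$ for the Maxwellian with the same moments as
$F$. We use the norms
\[
|F|_n:=\max_{|\alpha|\le n}\sup_z\jap z^n|\partial^\alpha F|,\qquad\|F\|_{L^2_2}:=\|\jap z^2F\|_{L^2}.
\]
Splitting the kernels at $|\zeta|=1$, and using $H^{3/4}\subset L^4$, we have for every unit ball $B_1$
\begin{equation}\label{eq:ker}
\big\|\big(\ab[G],\bb[G],\cb[G]\big)\big\|_{L^2(B_1)}\ls\|G\|_{L^2_2},\qquad
\|\nabla a*G\|_{L^\infty}+\|\bb[G]\|_{L^\infty}\ls\|\jap z^2G\|_{H^{3/4}} .
\end{equation}

\subsection{Profile, leaves, clocks}

The \emph{profile} is $g(t,y,v)=f(t,y+tv,v)$. For $t\ge1$ the leaves are
$H(t,\xi,z)=g(t,z,\xi-z/t)$. Under this measure-preserving change of variables, $\partial_t$,
$\nabla_v$, $\nabla_y$ become $\cT$, $\nabla_\xi$, $\nabla_z+t^{-1}\nabla_\xi$, and the homogeneity
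of $a$ gives \eqref{eq:leaf}. We put $\mm=\mm[H]$, $M=M_H$ and $r=H-M$. The conservation laws read
\begin{equation}\label{eq:mom}
\partial_t\mm=t^{-2}\,\nabla_\xi\cdot\int z\otimes(1,z,|z|^2)\,H\dd z .
\end{equation}
Note that $\kappa\le1$ and $\tau(t)\le t-1$ for $t\ge1$.

\subsection{The data class}

Fix $p>3$ and put $\lambda(v):=\eps\jap v^{-p}$, with $0<\eps\le1$. We often use that
$\lambda(\xi-z/t)/\lambda(\xi)$ and its inverse are $\ls\jap z^p$ for $t\ge1$.

\begin{defin}
Given $N,K$ and $A\ge1$, the class $\mathfrak D(\eps,A)$ consists of the nonnegative
$f_0\in C^N(\R^6)$ with
\[
|\partial^\alpha f_0(x,v)|\le A\lambda(v)\jap x^{-K}\quad(|\alpha|\le N),\qquad
\int f_0(x,v)\dd x\ge\lambda(v)/A .
\]
\end{defin}

By the Cauchy estimates, the data of the main theorem of \cite{Li} belong to this class, for all
$N,K$ and a suitable $A$. So does $\lambda(v)F(x)$ for any nonzero $0\le F\in C_c^\infty$.

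\subsection{Results from the literature and main results}

We use the following results.
\begin{enumerate}[label=(E\arabic*)]
\item \cite[Thm.~1.1]{GS}, in infinitesimal form. Let $i(F)=\int|\nabla F|^2/F$. For smooth,
positive, rapidly decaying $F$, we have $\langle i'(F),Q(F,F)\rangle\le0$.
\item \cite[Thm.~1]{DV}, combined with the logarithmic Sobolev inequality. If $F$ has unit mass,
zero mean and unit temperature, then, with $F_*=F(z_*)$ and an absolute constant $c>0$,
\[
D_0(F):=\frac12\iint FF_*\big|(z-z_*)\times(\nabla\log F-\nabla\log F_*)\big|^2\ge
c\Big(\min_{|e|=1}\int F|z\times e|^2\Big)\int F\log\frac F{M_F}.
\]
\item \cite[Lemma~5 and Cor.~1]{Guo}, after scaling. Let $\Mb$ be a Maxwellian with parameters in a
compact set, and $\Pi$ the orthogonal projection of $L^2(\Mb)$ onto
$\mathrm{span}\{1,z_i,|z|^2\}$. Then
\[
-\int\big(Q(\Mb,\Mb\psi)+Q(\Mb\psi,\Mb)\big)\psi\gtrsim\|\psi-\Pi\psi\|_*^2,\qquad
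\|\psi\|_*^2:=\int\Mb\big(\jap z^\gamma|\nabla\psi|^2+\jap z^{\gamma+2}\psi^2\big).
\]
\item Oleinik's inequality \cite{OR}: if $\mathbf A\ge0$ is a matrix field on $\R^d$ and $X$ is a
symmetric matrix, then
$|\partial_i\mathbf A:X|^2\ls\|\nabla^2\mathbf A\|_\infty\operatorname{tr}(X\mathbf AX)$. In the
scalar case we use the local form, due to Glaeser: $|\nabla G(z)|^2\ls G(z)\|G\|_{C^2(B_1(z))}$ for
$G\ge0$.
\end{enumerate}
We also use standard interpolation inequalities, and the solvability and the maximum principle for
linear degenerate parabolic equations with bounded smooth coefficients \cite{OR}.

Below, uniqueness is meant among nonnegative classical solutions for which
$\jap v^p\partial^\alpha g$, $|\alpha|\le2$, is bounded on bounded time intervals.

\begin{theo}[Main theorem]\label{thm:main}
Let $\gamma\in[-3,-2]$ and $p>3$. There are $N$ and $K$, depending only on $\gamma$ and $p$, with the
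following property. For every $A\ge1$ there are $\eps_0,C>0$ such that, for $\eps\le\eps_0$ and
$f_0\in\mathfrak D(\eps,A)$:
\begin{enumerate}[label=(\roman*)]
\item \emph{Global existence.} There is a unique global nonnegative classical solution. For all
$t\ge0$,
\[
g\le C\lambda(v)\jap y^{-K},\qquad|\partial^\alpha_{y,v}g|\le C\lambda(v)\jap y^{-10}\quad(|\alpha|\le N-5).
\]
\item \emph{Thermalization.} There is $g_\infty(y,v)$, a Maxwellian in $y$ for every $v$, such that
for $t\ge1$
\[
|g(t,y,v)-g_\infty(y,v)|\le C\lambda(v)\jap y^{-10}\Big(\big(1+\lambda(v)\tau(t)\big)^{-3/2}+t^{-1}\Big).
\]
Moreover $|\partial_\xi^\beta(\mm(t,\xi)-\mm[g_\infty(\cdot,\xi)])|\le C\lambda(\xi)/t$ for
$|\beta|\le N-5$.
\item \emph{Rates.} For $1\le q\le\infty$ and $t\ge1$,
\[
\|g(t)-g_\infty\|_{L^q(\R^6)}\le C\eps\big(1+\eps\tau(t)\big)^{-1+3/(pq)} .
\]
\item \emph{Sharpness.} Suppose that, for every $v$, the $L^1$ distance of $f_0(\cdot,v)$ from the
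Maxwellians is at least $d\lambda(v)$, where $d>0$, and that $\eps\le d/C$. Then the reverse of the
inequality in (iii) holds, with a positive constant depending also on $d$.
\end{enumerate}
\end{theo}

\begin{theo}[Stability of vacuum at $\gamma=-2$]\label{thm:end}
Let $\gamma=-2$, $p>3$ and $\theta\in(0,1)$. There are $N,\eps_0,C$ such that the following holds.
If $\eps\le\eps_0$, $0\le f_0\in C^N$ and
\[
|\partial^\alpha f_0|\le\eps\jap x^{-N}\jap v^{-p}\qquad(|\alpha|\le N),
\]
then there is a unique global nonnegative classical solution. There is $g_\infty$, with
$g_\infty(\cdot,v)$ a Maxwellian or zero for every $v$, such that $g(t)\to g_\infty$ in $L^1(\R^6)$
and
\[
\|g(t)-g_\infty\|_{L^\infty(\R^6)}\le C\Big(\frac\eps{1+\eps\log t}\Big)^{\theta}\qquad(t\ge1).
\]
\end{theo}

By Theorem~\ref{thm:main}(iv), no exponent $\theta>1$ is possible.

\section{Local theory}\label{sec:local}

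We call $g$ \emph{regular} if it is smooth and, on each compact time interval,
$|\partial^\alpha g|\le C_{\alpha,k}\jap y^{-k}\jap v^{-p}$ for all $\alpha,k$, and
$g\ge ce^{-\jap y}\jap v^{-p}$. We prove all estimates for regular solutions. For these, all
integrations by parts below are justified.

A \emph{weight} is a function $\omega=\jap y^k\jap v^q$ with $k\ge0$ and $0\le q\le p$. Given
$\mu=\mu(t)\ge1$, put
\[
Z=(Z_y,Z_v)=(\nabla_y,\mu^{-1}\nabla_v),\qquad\|g\|_{n,\omega}=\max_{j\le n}\sup_{y,v}\omega|Z^jg| .
\]
The profile solves
\[
\partial_tg=\int a(\zeta)g(y+t\zeta,v-\zeta)\dd\zeta:(\nabla_v-t\nabla_y)^2g
-g\int c(\zeta)g(y+t\zeta,v-\zeta)\dd\zeta=:\mathbf A[g]:Z^2g+\mathbf c[g]g .
\]
Here $\mathbf A[h]$ and $\mathbf c[h]$ are linear in $h$, and nonnegative if $h\ge0$. We have
\begin{equation}\label{eq:coef}
|Z^j\mathbf A[h]|+|Z^j\mathbf c[h]|\ls\mathfrak k(t)\|h\|_{j,\omega}
\end{equation}
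in each of the following two \emph{admissible} cases:
\begin{enumerate}[label=(\alph*)]
\item $q=p$, $\mu=1$, $t\ge0$, with $\mathfrak k=(1+t)^2$;
\item $k\ge4$, $\mu=t^\nu$ with $0\le\nu\le1$, $t\ge1$, with $\mathfrak k=\kappa$.
\end{enumerate}
In case (a) we use $\int(|a|+|c|)(\zeta)\jap{v-\zeta}^{-p}\dd\zeta\ls1$. In case (b) we use
$\int(t^2|a|+|c|)(\zeta)\jap{y+t\zeta}^{-4}\dd\zeta\ls\kappa$ and $\nabla_v-t\nabla_y=\mu Z_v-tZ_y$.

\begin{lem}[Tame estimates]\label{lem:tame}
Let $\omega$ be admissible, $\omega'$ any weight, and $n\ge2$. A regular solution satisfies
\[
\|g(t)\|_{n,\omega}\le C\mathcal E\|g(t_0)\|_{n,\omega},\quad
\|g(t)\|_{0,\omega'}\le C\mathcal E\|g(t_0)\|_{0,\omega'},\quad
\|\nabla_vg(t)\|_{0,\omega}\le C\mathcal E\|\nabla_vg(t_0)\|_{0,\omega},
\]
where $\mathcal E=\exp\big(C\int_{t_0}^t\mathfrak k\|g\|_{2,\omega}\big)$, and $C$ depends only on
$\gamma,n,\omega,\omega'$.
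\end{lem}

\begin{proof}
Let $h\ge0$ and $\partial_tu=\mathbf A[h]:Z^2u+\mathbf c[h]u$. Put $U=\sum_{j\le n}|Z^ju|^2$. In the
equation for $U$, the diffusion produces the term
$-2\sum_{|J|\le n}\mathbf A\,ZZ^Ju\cdot ZZ^Ju$, where $J$ runs over ordered tuples of indices. By
(E4) and \eqref{eq:coef}, this term absorbs the commutators with exactly one derivative on
$\mathbf A$, up to $C\mathfrak k\|h\|_{2,\omega}U$. The terms from $\mu'\ge0$ have a good sign. The
other commutators are bounded by interpolation:
\[
\|h\|_{i,\omega}\|u\|_{n+2-i,\omega'}\ls
P:=\|h\|_{2,\omega}\|u\|_{n,\omega'}+\|h\|_{n,\omega}\|u\|_{2,\omega'}\qquad(2\le i\le n).
\]
Since $|Z\omega'|+|Z^2\omega'|\ls\omega'$, the maximum principle for $\omega'^2U$ gives
\begin{equation}\label{eq:lin}
\|u(t)\|_{n,\omega'}^2\ls\|u(t_0)\|_{n,\omega'}^2+\int_{t_0}^t\mathfrak k\,P\,\|u\|_{n,\omega'} .
\end{equation}
Take $u=h=g$ and $\omega'=\omega$ to get the first bound. The second is the maximum principle for
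$\omega'g$. For the third, apply the maximum principle to $\omega u$, where $u=\partial_{v_i}g$ solves
\begin{equation}\label{eq:diff}
\partial_tu=\mathbf A[g]:Z^2u+\mathbf c[g]u+\mathbf A[u]:Z^2g+\mathbf c[u]g .\qedhere
\end{equation}
\end{proof}

\begin{lem}[Existence and continuation]\label{lem:local}
Regular data have a regular solution. It can be continued as long as $\|g\|_{2,\omega}$ stays bounded
for some admissible $\omega$. Solutions are unique in the class of Section~\ref{sec:setting}.
\end{lem}

\begin{proof}
Iterate $\partial_tg^{j+1}=\mathbf A[g^j]:Z^2g^{j+1}+\mathbf c[g^j]g^{j+1}$. The iterates are
nonnegative. By \eqref{eq:lin} in case (a), they are bounded in $\|\cdot\|_{2,\jap v^p}$ on a time
interval that depends only on this norm of the data and on the initial time. On that interval,
\eqref{eq:lin} is linear in the higher norms, so these are bounded too. Differences of iterates
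solve an equation of the form \eqref{eq:diff}, and they converge in $\|\cdot\|_{0,\jap v^p}$. The
same estimate gives uniqueness. The lower bound holds because $\mathbf c\ge0$ and
$e^{-Ct-\jap y}\jap v^{-p}$ is a subsolution. Finally, if $\|g\|_{2,\omega}$ is bounded on a bounded
interval, then so is every $\|g\|_{n,\omega}$, by Lemma~\ref{lem:tame}. Then so is every
$\|g\|_{n,\omega'}$, by \eqref{eq:lin}.
\end{proof}

\section{Forced homogeneous trajectories}\label{sec:hom}

\begin{prop}[Relaxation with polynomial constants]\label{prop:relax}
There are an integer $m\ge10$ and $C_*\ge1$, depending only on $\gamma$, with the following property.
Let $R\ge2$, and let $F$ solve $\partial_sF=Q(F,F)+S$ on $[0,s_1]\times\R^3$. Suppose that $F$ and
$S$ are Schwartz, uniformly in $s$, and that $F\ge ce^{-C\jap z}$ for some $c,C>0$. Assume
\[
\int F(0)\ge R^{-1},\qquad|F(0)|_m\le R,\qquad|S|_m\le\sigma(s),\qquad|S|\le\sigma(s)\jap z^{-m}\sqrt F,
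\]
where $\int_0^{s_1}\sigma\le R^{-C_*}$, and $\sigma(s)\le s^{-15/8}$ for $s\ge1$. Then on $[0,s_1]$
\[
|F|_{10}\le R^{C_*},\qquad|F-M_F|_{10}\le R^{C_*}(1+s)^{-7/4}.
\]
Moreover the mean of $F$, its mass and temperature, and their inverses, are bounded by $R^{C_*}$.
\end{prop}

The next lemma controls the Fisher information near the zeros of a function.

\begin{lem}\label{lem:sub}
If $G>0$ and $|G|_{10}\le1$, then $\int_{\{G\le h\}}|\nabla G|^2/G\ls h^{1/12}$ for $0<h\le1$.
\end{lem}

\begin{proof}
Let $\phi$ be the restriction of $G$ to a line parallel to an axis. By Taylor's formula,
$|\phi'|\le\phi/t+\frac t2(|\phi''|+t)$ for all $t>0$. Taking
$t^2=\phi/(|\phi''|+\phi^{1/3})$, we obtain $\phi'^2/\phi\le3(|\phi''|+\phi^{1/3})$.

Consider an interval of length $h^{1/4}$. Since $|\phi'''|\le1$, either $|\phi''|\le2h^{1/4}$ on the
whole interval, or $|\phi''|\ge h^{1/4}$ on the whole interval. In the second case $\{\phi\le h\}$
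meets it in measure $\ls h^{3/8}$. In both cases the mean of
$\mathbf 1_{\{\phi\le h\}}\phi'^2/\phi$ over the interval is $\ls h^{1/8}$. Hence the centered cube
of side $\ell\ge1$ contributes $\ls\ell^3h^{1/8}$ to the integral. Its complement contributes
$\ls\ell^{-7}$, by (E4). Take $\ell=h^{-1/80}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:relax}]
We write $X\pl Y$ for $X\le R^CY$, where $C$ does not depend on $R$, $s$ or $C_*$. The integer $m$ is
fixed in Step~3, and $C_*$ at the end. Put $\omega=\jap z^{-10}$.

\emph{Step 0: the bootstrap assumption.} At $s=0$ the parameters of $M_F$ satisfy the claimed bounds
with a fixed power of $R$. For the lower bound on the temperature we use $F(0)\le R$. The moments
change by $\ls\int\sigma$, so these bounds persist if $C_*$ is large. By (E4),
$i(F(0)+\eta\omega)\ls R$ for $0\le\eta\le1$. Sobolev's inequality gives $\|G\|_{L^3}\le C_Si(G)$.
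Fix $C_0$ with
\[
\|M_{F(s)}\|_{L^3}+1\le R^{C_0},\qquad C_S\big(i(F(0)+\eta\omega)+1\big)\le R^{C_0}.
\]
We work on the largest interval $[0,s_2]$ on which $\|F\|_{L^3}\le2R^{C_0}$.

Half of the mass lies in a ball $B$ of radius $R^C$ about $0$. By H\"older's inequality, the part of
$B$ within distance $R^{-C'}$ of any line carries less than a quarter of the mass. Since
$a(z-z_*)e\cdot e=|z-z_*|^\gamma\operatorname{dist}(z_*,z+\R e)^2$ for $|e|=1$, it follows that
\begin{equation}\label{eq:ell}
\ab[F]\ge R^{-C}\jap z^\gamma I,\qquad\cH:=\int F\log\frac F{M_F}\pl D_0(F).
\end{equation}
For the second bound we used (E2), after normalizing $F$.

\emph{Step 1: entropy.} Let
$D=\frac12\iint FF_*\,|z-z_*|^\gamma\,|(z-z_*)\times(\nabla\log F-\nabla\log F_*)|^2$. Since $M_F$
has the moments of $F$, we have $\cH'=-D+\int S\log(F/M_F)$. From $\log x\le x-1$ we get
\[
\sqrt F\,\Big|\log\frac F{M_F}\Big|\le\big|\sqrt F-\sqrt{M_F}\big|\Big(2+\log_+\frac F{M_F}\Big),\qquad
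\big\|\sqrt F-\sqrt{M_F}\big\|_{L^2}^2\le\cH .
\]
Also $\log_+(F/M_F)\pl\jap z^2+\sqrt F$. Therefore
\begin{equation}\label{eq:ent}
\cH'\le-D+R^C\sigma\cH^{1/2}.
\end{equation}
As $\cH(0)\pl1$, this gives $\cH\pl1$ and $\int_0^{s_2}D\pl1$.

\emph{Step 2: moments.} Let $\cM_j=\int\jap z^jF$, $k=m-4$, $\phi=\jap z^k$ and $\zeta=z-z_*$. We have
\[
\int Q(F,F)\phi=-\frac12\iint FF_*\,a(\zeta)(\nabla\log F-\nabla\log F_*)\cdot(\nabla\phi-\nabla\phi_*).
\]
On $|\zeta|\le1$ we have $|\nabla\phi-\nabla\phi_*|^2\ls|\zeta|^2\jap z^{k-2}\jap{z_*}^{k-2}$. By
Cauchy--Schwarz, this region contributes $\ls D^{1/2}\cM_{k-2}$. On $|\zeta|>1$ we integrate by
parts. There is no boundary term, since $a(\zeta)\zeta=0$. The result is
\[
k\iint_{|\zeta|>1}FF_*|\zeta|^\gamma\Big[-\big(\jap z^{k-2}-\jap{z_*}^{k-2}\big)\big(|z|^2-|z_*|^2\big)
+\frac{k-2}2\big(\jap z^{k-4}+\jap{z_*}^{k-4}\big)|z\times z_*|^2\Big].
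\]
Since $|z\times z_*|\le|\zeta|\min\{|z|,|z_*|\}$ and $\gamma\le-2$, the second term is
$\ls\cM_2\cM_{k-4}$. The first integrand is nonpositive. Keeping only $z_*\in B$ and $|z|\ge R^C$, we
find
\[
\cM_k'\le-R^{-C}\cM_{k-3}+R^C\big(\cM_{k-4}+D^{1/2}\cM_{k-2}+\sigma\big).
\]
Now use $\cM_{k-2}^2\le\cM_{k-3}\cM_{k-1}$, H\"older's inequality and Young's inequality. This gives
$\cM_k'\pl1+\sigma+D\cM_k^{1-1/k}$. By Step~1,
\begin{equation}\label{eq:Mk}
\cM_k\pl1+s .
\end{equation}

\emph{Step 3: derivatives.} Let $j$ be a large integer, $l=14(j+1)$, and
\[
P=1+\|\jap z^lF\|_{L^2},\qquad Y=1+\|\jap z^{-3/2}F\|_{H^{j+1}} .
\]
By H\"older's inequality, $P^2\ls1+\cM_{4l}^{1/2}\|F\|_{L^3}^{3/2}$, so $P\pl(1+s)^{l/k}$. By
interpolation,
\[
\|\jap z^2F\|_{H^\varsigma}\ls PY^{\varsigma/(j+1)}\qquad(0\le\varsigma\le j+\tfrac34).
\]
For $|\alpha|\le j$ write $\partial^\alpha Q(F,F)=\nabla\cdot(\ab[F]\nabla\partial^\alpha F+J)$. Then
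$J$ is a sum of terms $\ab[\partial^\beta F]\nabla\partial^{\alpha-\beta}F$ with $\beta\ne0$, and of
terms $\bb[\partial^\beta F]\partial^{\alpha-\beta}F$. We bound the coefficients in $L^\infty$ by
\eqref{eq:ker}, moving one derivative onto $a$ in the terms of the first kind. In each product the
two Sobolev indices add up to at most $j+\frac34$. With \eqref{eq:ell} we obtain
\[
\frac{\mathrm d}{\mathrm ds}\|F\|_{H^j}^2\le-R^{-C}Y^2+CP^2Y^{2-\frac1{4(j+1)}}+C\sigma\|F\|_{H^j}
\le R^CP^{16(j+1)}+C\sigma\|F\|_{H^j}.
\]
If $k\ge16(j+1)l$, it follows that $\|F\|_{H^j}\pl1+s$.

Now let $G=F-M_F$, and interpolate on unit balls between $\|G\|_{L^1}$, the moment bound
\eqref{eq:Mk} and this $H^j$ bound. Choosing first $j$ and then $m$ large, we get
\begin{equation}\label{eq:interp}
|G|_{606}\pl(1+s)^{1/100}\|G\|_{L^1}^{99/100},\qquad|F|_{606}\pl(1+s)^{1/100}.
\end{equation}

\emph{Step 4: decay.} Let $L\ge1$. By (E4), the region $|\zeta|>L$ contributes
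$\ls L^{-600}|F|_{606}^2$ to $D_0$. On $|\zeta|\le L$ we have $|\zeta|^\gamma\ge L^{-3}$. By
\eqref{eq:ell},
\[
D\ge L^{-3}\big(R^{-C}\cH-R^CL^{-600}(1+s)^{1/50}\big).
\]
Take $L^{600}=R^{C'}(1+s)^{1/50}/\cH$. Then \eqref{eq:ent} shows that $y=\cH^{1/2}$ satisfies
\[
y'\le-R^{-C}s^{-1/100}y^{101/100}+R^Cs^{-15/8}\qquad(s\ge1).
\]
Since $\frac95\cdot\frac{101}{100}+\frac1{100}<\frac{15}8$, the function $R^{C''}s^{-9/5}$ is a
supersolution for $C''$ large. Hence $\|G\|_{L^1}\pl y\pl(1+s)^{-9/5}$. By \eqref{eq:interp},
\begin{equation}\label{eq:dec}
|F-M_F|_{10}\pl(1+s)^{-7/4},\qquad|F|_{10}\pl1\qquad\text{on }[0,s_2].
\end{equation}

\emph{Step 5: the Fisher information.} By \eqref{eq:dec} there is $S_*=R^C$ such that
$\|F\|_{L^3}\le R^{C_0}$ for $S_*\le s\le s_2$. For $s\le\min\{S_*,s_2\}$ put $F_\eta=F+\eta\omega$.
Then
\[
\partial_sF_\eta=Q(F_\eta,F_\eta)+\tilde S,\qquad|\tilde S|+|\nabla\tilde S|\pl(\sigma+\eta)\omega .
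\]
The logarithmic derivatives of $F_\eta$ are bounded. So (E1) applies to $e^{-\delta|z|^2}F_\eta$,
and to $F_\eta$ by dominated convergence as $\delta\to0$. By (E4), $q:=|\nabla F_\eta|^2/F_\eta\pl\omega$.
Using $F_\eta\ge\eta\omega$, we get
\[
\frac{\mathrm d}{\mathrm ds}i(F_\eta)\le\int\frac{2\nabla F_\eta\cdot\nabla\tilde S-q\tilde S}{F_\eta}
\pl\frac\sigma\eta+\eta^{1/2}+\int q\,\frac{\eta\omega}{F_\eta}
\pl\frac\sigma\eta+\eta^{1/24}.
\]
In the last step we split the integral at $F_\eta=\eta^{1/2}$ and used Lemma~\ref{lem:sub}. Choose
$\eta$ as a large negative power of $R$, and then $C_*$ large. Then $i(F_\eta)$ increases by at most
$1$ up to time $S_*$. Thus $\|F\|_{L^3}\le\|F_\eta\|_{L^3}\le R^{C_0}$ there as well. Hence
$s_2=s_1$, and \eqref{eq:dec} is the claim, after enlarging $C_*$.
\end{proof}

\section{Leaf energies}\label{sec:energy}

\subsection{Standing assumptions}

With $m$ from Proposition~\ref{prop:relax}, we fix
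\[
N=m+6,\quad k=10p+40,\quad L=5N+2k+7,\quad K\ge p+14L+(N-4)(2m+2p+14).
\]
In Sections~\ref{sec:energy} and~\ref{sec:boot}, the constants $c$, $C$ and those implicit in $\ls$
depend only on $\gamma,p,A$. We choose three more constants in the order $\Lambda$, $B$, $T_0$, and
we show any dependence on them. Put
\[
\vartheta(t,\xi)=1+\lambda(\xi)\big(\tau(t)-\tau(T_0)\big)\le t,\qquad\Mb=M/\lambda(\xi).
\]
Unless another argument is shown, $\lambda$ and $\vartheta$ are evaluated at $\xi$, and $v=\xi-z/t$.
We consider a regular solution on $[T_0,T]$ that satisfies, for all $t$ and $\xi$,
\begin{equation}\label{eq:B}
\|\jap z^5H\|_{H^N(B_1(\xi)\times\R^3)}\le B\lambda,\qquad H\le B\lambda\jap z^{p-K}.
\end{equation}
We also assume the following bounds, which are derived from \eqref{eq:B} in Section~\ref{sec:boot}.
\begin{enumerate}[label=(H\arabic*)]
\item The parameters of $\Mb$ lie in a compact set that depends only on $\gamma,p,A$, and
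$|r|_{10}\ls\lambda\vartheta^{-7/4}$.
\item $|r|+|\nabla_zr|\ls\lambda\vartheta^{-13/8}\jap z^{-L}$.
\item $\|\mm\|_{H^{N-1}(B_1(\xi))}\ls\lambda$. In particular $|\nabla_\xi\mm|\ls\lambda$.
\end{enumerate}
By (H1), and as in \eqref{eq:ell}, we have $\ab[H]\gtrsim\lambda\jap z^\gamma I$ and
$|\ab[H]|+|\bb[H]|+|\cb[H]|\ls\lambda$.

\subsection{Polynomial supersolutions}

\begin{lem}\label{lem:super}
Assume (H1). Let $\Psi(z,v)>0$ be radial in $z$, with $z\cdot\nabla_z\Psi\le-2\Psi$ for $|z|\ge1$.
Suppose that $|\partial_z^\alpha\partial_v^\beta\Psi|\ls\Lambda^{|\beta|}\jap z^{-|\alpha|}\Psi$ for
$|\alpha|+|\beta|\le2$. Then $w(z)=\Psi(z,\xi-z/t)$ satisfies
\[
Q(H,w)\le\lambda\big(-c\jap z^\gamma+C\,\mathbf 1_{\{|z|\le C\}}+C\Lambda^2t^{-2}\big)w .
\]
\end{lem}

\begin{proof}
Let $F=H/\lambda\ls\jap z^{-10}$, with mass $\rho\simeq1$, and let $\hat z=z/|z|$. We split the
convolutions at $|z-z_*|=|z|/2$. As $|z|\to\infty$,
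\[
\operatorname{tr}\ab[F]=(2\rho+o(1))|z|^{\gamma+2},\quad-\cb[F]\le(2\rho+o(1))|z|^\gamma,\quad
\ab[F]\hat z\cdot\hat z=\int|z-z_*|^\gamma|z_*\times\hat z|^2F_*\ls|z|^\gamma .
\]
Since $\Psi$ is radial, it follows that
$\ab[F]:\nabla_z^2\Psi-\cb[F]\Psi\le(-4\rho+2\rho+o(1))|z|^\gamma\Psi$. The other terms of $Q(F,w)$
are $\ab[F]:(-2t^{-1}\nabla_z\nabla_v\Psi+t^{-2}\nabla_v^2\Psi)$. The vectors
$\nabla_z\partial_{v_j}\Psi$ are parallel to $\hat z$, and $|\ab[F]\hat z|\ls\jap z^{\gamma/2}$. So
these terms are
\[
\ls\big(\Lambda t^{-1}\jap z^{\gamma/2-1}+\Lambda^2t^{-2}\big)\Psi\ls\big(\jap z^{\gamma-2}+\Lambda^2t^{-2}\big)\Psi .
\]
On bounded sets the claim follows from the boundedness of the coefficients.
\end{proof}

\subsection{The weight}

Fix $\xi_0\in\R^3$. All bounds will be uniform in $\xi_0$. For $\Lambda\ge1$ put
\[
\Gamma(t,\xi)=\lambda(\xi)^2\jap{\xi-\xi_0}^4e^{-\Lambda\vartheta(t,\xi)^{-1/8}},\qquad
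\cW=\Gamma(t,\xi)\Mb+\frac{\Gamma(t,v)}{\jap z^k\big(\jap z^k+\vartheta(t,v)\big)^2}.
\]
We write $\cW=\Gamma(t,\xi)W$ and $W=\Mb+w$. The first part of $\cW$ is an exact Maxwellian on each
leaf. The second is a function of $(t,v,z)$, on which $\cT$ acts as $\partial_t$.
Lemma~\ref{lem:super} applies to $w$.

Let $T_0\ge\Lambda e^\Lambda$. The exponential factors of $\Gamma(t,v)$ and $\Gamma(t,\xi)$ have
ratio $\ls1$ if $|z|\le t/\Lambda$, and ratio at most $e^\Lambda\le\jap z$ otherwise. So
$\Gamma(t,v)/\Gamma(t,\xi)$ and its inverse are $\ls\jap z^{2p+5}$. Consequently
\begin{equation}\label{eq:w}
\vartheta^{-2}\jap z^{-4k}\ls w\ls\vartheta^{-2}\jap z^{-k/2},\qquad|\nabla_zw|\ls w,\qquad
|\nabla_zW|\ls\jap zW .
\end{equation}
The lower bound on $w$ implies $\jap z^j\Mb/W\ls(1+\log\vartheta)^{j/2}$ for $j=2,3$. With (H3), this
gives
\begin{equation}\label{eq:slow}
|\nabla_\xi\log\Gamma|+|\nabla_{\xi,z}\log\cW|\ls\Lambda+\log\vartheta .
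\end{equation}

Next we differentiate along $\cT$. By \eqref{eq:mom}, \eqref{eq:B} and (H3),
\[
\cT\log(\Gamma\Mb)\ge\tfrac\Lambda8\kappa\lambda\vartheta^{-9/8}-C_{B,\Lambda}t^{-2}\jap z^3 .
\]
For the second part of $\cW$, the logarithmic derivative equals
\[
\tfrac\Lambda8\kappa\lambda(v)\vartheta(t,v)^{-9/8}-\frac{2\kappa\lambda(v)}{\jap z^k+\vartheta(t,v)} .
\]
Since $\jap z^3\Mb/W\ls t^{1/2}$, we conclude that
\begin{equation}\label{eq:TW}
\frac{\cT\cW}{\cW}\ge c\Lambda\,\kappa\lambda\vartheta^{-9/8}\jap z^{-3p}
-C\kappa\lambda\jap z^{-7}\frac wW-C_{B,\Lambda}t^{-3/2}.
\end{equation}

For a function $u(z)$ on a leaf, put $\psi=u/W$ and
\[
\cD[u]=\int\jap z^{-3}W\big(\psi^2+|\nabla\psi|^2\big)\dd z,\qquad X[u]=\int\jap z^{10}u^2\dd z .
\]
By \eqref{eq:w},
\begin{equation}\label{eq:DX}
\|u\|_{L^2_2}^2\ls\int\jap z^{-6}\frac{u^2+|\nabla u|^2}W\ls\cD[u],\qquad
X[u]\ls\int\jap z^{-3p}\frac{u^2}W .
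\end{equation}

\subsection{Coercivity}

\begin{lem}\label{lem:coer}
If $u$ is Schwartz and $\mm[u]=0$, then
\[
\int\big(Q(H,u)+Q(u,M)\big)\frac uW\le
\lambda\Big(-c\,\cD[u]+C\vartheta^{-2}X[u]+C\Lambda^2t^{-2}\int\frac{u^2}W\Big).
\]
\end{lem}

\begin{proof}
We divide $H$, $M$ and $r$ by $\lambda$, so that $\lambda=1$ and $M=\Mb$. Write $u=\Mb\psi+w\psi$.
For any $G$ and any weight $V$, integration by parts gives
\begin{equation}\label{eq:id}
\int Q(G,V\psi)\psi=-\int V\,\ab[G]\nabla\psi\cdot\nabla\psi+\frac12\int Q(G,V)\psi^2 .
\end{equation}

\emph{Step 1: the tail.} Let $\cD_w=\int\jap z^{-3}w(\psi^2+|\nabla\psi|^2)$. On a fixed ball we have
$w\psi^2\ls\vartheta^{-2}u^2$. So \eqref{eq:id} and Lemma~\ref{lem:super} give
\[
\int Q(H,w\psi)\psi\le-c\,\cD_w+C\vartheta^{-2}X[u]+C\Lambda^2t^{-2}\int u^2/W .
\]

\emph{Step 2: large $\vartheta$.} The remaining terms are
\[
\big[Q(\Mb,\Mb\psi)+Q(\Mb\psi,\Mb)\big]+Q(r,\Mb\psi)+Q(w\psi,\Mb).
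\]
Since $\mm[\Mb\psi]=-\mm[w\psi]$, we have $\|\Pi\psi\|_*^2\ls\vartheta^{-2}\cD_w$ by \eqref{eq:w}. By
(E3), the bracket contributes at most $-c\|\psi\|_*^2+C\vartheta^{-2}\cD_w$.

The function $r$ has zero mass and momentum. A second-order Taylor expansion of $a$, and (H1), give
$|\ab[r]|+|\cb[r]|\ls\vartheta^{-7/4}\jap z^\gamma$. By \eqref{eq:id}, the second term contributes
$\ls\vartheta^{-7/4}\|\psi\|_*^2$.

By \eqref{eq:ker}, the third term contributes
$\ls\|w\psi\|_{L^2_2}\|\psi\|_*\ls\vartheta^{-1}\cD_w^{1/2}\|\psi\|_*$.

Hence there is $\vartheta_0\ls1$ such that, for $\vartheta\ge\vartheta_0$, all these errors are
absorbed by the two negative terms. This proves the lemma in that case, because
$\cD[u]\le\cD_w+\|\psi\|_*^2$.

\emph{Step 3: $\vartheta\le\vartheta_0$.} Now $W\gtrsim\jap z^{-4k}$, so
$\int\jap z^2\Mb\psi^2\ls X[u]$. By \eqref{eq:id} and \eqref{eq:ker},
\[
\int\big(Q(H,\Mb\psi)+Q(u,\Mb)\big)\psi\le-c\int\jap z^{-3}\Mb\big(\psi^2+|\nabla\psi|^2\big)+CX[u],
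\]
and $1\ls\vartheta^{-2}$.
\end{proof}

\subsection{The top-order unknowns and the commutators}

Let $\partial^\alpha$ be a derivative of order $N$ in $(\xi,z)$. Then $u_\alpha:=\partial^\alpha r$
has $\mm[u_\alpha]=0$. If $\partial^\alpha$ contains a $z$-derivative, put $\pi_\alpha=0$. Otherwise
define $\pi_\alpha\in\mathrm{span}\{1,z_i,|z|^2\}$ by
$\Mb\pi_\alpha=(\partial M/\partial\mm)\cdot\partial^\alpha\mm$. Put
\[
h_\alpha=u_\alpha+\Mb\pi_\alpha,\qquad\cR_\alpha=\partial^\alpha H-h_\alpha,\qquad
X=\sum_\alpha X[h_\alpha],\qquad\cD=\sum_\alpha\cD[u_\alpha].
\]
If $\pi_\alpha\ne0$, then $\partial^\alpha\mm=\mm[h_\alpha]$. So the coefficients of $\pi_\alpha$ are
$\ls X[h_\alpha]^{1/2}$, and $X[u_\alpha]\ls X[h_\alpha]$.

The remainder $\cR_\alpha$ is a sum of terms of the form $M\times$(polynomial in $z$)$\times$(product
of factors $\partial_\xi^\beta\mm/\lambda$). Each factor has order at most $N-1$, and the total order
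is at most $N$. In $\cT\cR_\alpha$ there is a factor $t^{-2}$, and one more derivative falls on
$\mm$ or, by \eqref{eq:mom}, on a moment of order at most three. In each product, all factors but one
are bounded by Sobolev's inequality. Thus (H3) and \eqref{eq:B} give, for every unit cube $I$ in
$\xi$,
\begin{equation}\label{eq:R}
\int_I\!\int\frac{\cR_\alpha^2}{\Mb}\ls\lambda^2,\qquad
\int_I\!\int\frac{|\cT\cR_\alpha|^2}{\Mb}\le C_Bt^{-4}\lambda^2 .
\end{equation}
In the same way, there is $Y(t,\xi)\ge0$ with $\int_IY\ls\lambda^2$ such that, with
$\nabla=\nabla_{\xi,z}$,
\begin{equation}\label{eq:Y}
\|\nabla^NH\|_{L^2_2}^2+\int\jap z^3\frac{|\nabla^NM|^2+|\nabla^N\nabla_zM|^2}W\dd z\ls X+Y .
\end{equation}

Since $Q(H,H)=Q(H,r)+Q(r,M)$, we have
$\partial^\alpha Q(H,H)=Q(H,u_\alpha)+Q(u_\alpha,M)+\nabla_z\cdot J_\alpha$, where
\[
J_\alpha=\sum_{0\ne\beta\le\alpha}\binom\alpha\beta
\Big(\mathcal B(\partial^\beta H,\partial^{\alpha-\beta}r)+\mathcal B(\partial^{\alpha-\beta}r,\partial^\beta M)\Big).
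\]

\begin{lem}\label{lem:comm}
For every $\eta_0\in(0,1]$,
\[
\iint\frac{\jap z^3|J_\alpha|^2}{\lambda\cW}\le
\int\frac\lambda\Gamma\big(C\eta_0^2\cD+C_{\eta_0}\vartheta^{-5/4}X\big)\dd\xi
+C_{\eta_0,\Lambda}\int\frac{\lambda\vartheta^{-9/8}}{\jap{\xi-\xi_0}^4}\dd\xi .
\]
\end{lem}

\begin{proof}
Fix a unit cube $I$ in $\xi$. On it $\lambda$, $\vartheta$ and $\jap{\xi-\xi_0}$ are comparable to
constants. Tile $I\times\R^3$ by cubes $\mathcal Q$ of side $d$, with
$d^{-1}\simeq\Lambda+\log\vartheta$. By \eqref{eq:slow}, $\Gamma$ and $W$ are comparable to constants
on each $\mathcal Q$, with bounds that do not depend on $\Lambda$.

Let $\beta\ne0$ and $\eta\in(0,1]$. With all norms taken on $\mathcal Q$, we claim that
\begin{equation}\label{eq:GN}
\|\partial^\beta G_1\,\partial^{\alpha-\beta}G_2\|_2\ls\eta\|G_1\|_\infty\|\nabla^NG_2\|_2
+\eta^{-N}\|G_2\|_\infty\big(\|\nabla^NG_1\|_2+d^{-N}|\mathcal Q|^{1/2}\|G_1\|_\infty\big).
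\end{equation}
Indeed, let $[G]=\|\nabla^NG\|_2+d^{-N}|\mathcal Q|^{1/2}\|G\|_\infty$ and $\chi=|\beta|/N\ge1/N$. By
the H\"older and Gagliardo--Nirenberg inequalities, the left side is
$\ls(\|G_2\|_\infty[G_1])^\chi(\|G_1\|_\infty[G_2])^{1-\chi}$. Young's inequality then gives
\eqref{eq:GN}. We square \eqref{eq:GN}, multiply it by $\jap z^3/W$, and consider two kinds of terms.

\emph{First kind: $(G_1,G_2)=(\ab[H],\nabla_zr)$ or $(\bb[H],r)$.} Take $\eta=\eta_0\jap z^{-5}$,
with $z$ the center of the $z$-cube. We have $\|G_1\|_\infty\ls\lambda$. By (H2), \eqref{eq:w} and the
choice of $L$,
\[
\eta^{-2N}\jap z^3W^{-1}\|G_2\|_\infty^2\le C_{\eta_0}\lambda^2\vartheta^{-5/4}\jap z^{-10}.
\]
By \eqref{eq:ker} and \eqref{eq:Y}, $\int\jap z^{-10}|\nabla^NG_1|^2\dd z\ls X+Y$. By \eqref{eq:DX},
$\int\jap z^{-7}|\nabla^NG_2|^2W^{-1}\dd z\ls\cD$.

\emph{Second kind: $(G_1,G_2)=(\nabla_zM,\ab[r])$ or $(M,\bb[r])$.} Take $\eta=\eta_0$. We have
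$\jap z^3W^{-1}\|G_1\|_\infty^2\ls\lambda^2\jap z^{-10}$ and
$\|G_2\|_\infty\ls\lambda\vartheta^{-7/4}$. By \eqref{eq:ker} and \eqref{eq:DX},
$\int\jap z^{-10}|\nabla^NG_2|^2\dd z\ls\cD$. The term $\nabla^NG_1$ is bounded by \eqref{eq:Y}.

In both cases, we sum over the cubes $\mathcal Q$ above a fixed $\xi$-cube $I'$ of side $d$, and get
\[
\int_{I'}\!\int\frac{\jap z^3|J_\alpha|^2}W\le
\lambda^2\int_{I'}\Big(C\eta_0^2\cD+C_{\eta_0}\vartheta^{-5/4}\big(X+Y+d^{-2N}\lambda^2\big)\Big).
\]
Divide by $\lambda\Gamma$, and sum over $I'$ and $I$. For the last two terms use
$\lambda^2/\Gamma\le e^\Lambda\jap{\xi-\xi_0}^{-4}$, $\int_IY\ls\lambda^2$ and
$d^{-2N}\le C_\Lambda\vartheta^{1/8}$.
\end{proof}

\subsection{The energy inequality}

\begin{prop}\label{prop:energy}
Let $E(t)=\sum_{|\alpha|=N}\iint h_\alpha^2/\cW\dd z\dd\xi$. There is $\Lambda$, depending only on
$\gamma,p,A$, such that for $T_0\ge\Lambda e^\Lambda$
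\[
E'\le C_{B,\Lambda}t^{-3/2}(1+E)+C_\Lambda\int\kappa\lambda\vartheta^{-9/8}\jap{\xi-\xi_0}^{-4}\dd\xi .
\]
\end{prop}

\begin{proof}
\emph{Step 1: transport.} Since $z\cdot\nabla_\xi$ is a divergence in $\xi$,
\[
E'=\sum_\alpha\iint\Big(\frac{2h_\alpha\cT h_\alpha}{\cW}-\frac{h_\alpha^2}{\cW}\,\frac{\cT\cW}{\cW}\Big).
\]
We have $[\cT,\nabla_\xi]=0$ and $[\cT,\nabla_z]=t^{-2}\nabla_\xi$. So
$\cT h_\alpha-\kappa\,\partial^\alpha Q(H,H)$ is a sum of $-\cT\cR_\alpha$ and of terms
$t^{-2}(h_{\alpha'}+\cR_{\alpha'})$ with $|\alpha'|=N$. By \eqref{eq:R}, these contribute at most
$C_{B,\Lambda}t^{-2}(1+E)$.

\emph{Step 2: collisions on one leaf.} We drop the index $\alpha$, and write
\[
\frac hW=\frac uW+\pi-\varphi,\qquad\varphi:=\frac{\pi w}W .
\]
The pairing of $\partial^\alpha Q(H,H)$ with $\pi$ vanishes, by the conservation laws. The pairing
with $u/W$ is bounded by Lemma~\ref{lem:coer}, together with
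\[
\Big|\int J\cdot\nabla\frac uW\Big|\le\cD[u]^{1/2}\Big(\int\frac{\jap z^3|J|^2}W\Big)^{1/2}.
\]
For the pairing with $\varphi$, the bounds \eqref{eq:w} give
$\int\jap z^6W|\nabla\varphi|^2\ls X\int\jap z^{12}w\ls\vartheta^{-2}X$. By \eqref{eq:ker} and
\eqref{eq:DX},
\[
\int\jap z^{-6}W^{-1}\big|\mathcal B(H,u)+\mathcal B(u,M)\big|^2\ls\lambda^2\cD[u].
\]
Young's inequality now yields
\[
\int\partial^\alpha Q(H,H)\frac hW\le
\lambda\Big(-c\,\cD[u]+C\vartheta^{-2}X+C\Lambda^2t^{-2}\int\frac{h^2}W\Big)+\frac C\lambda\int\frac{\jap z^3|J|^2}W .
\]

\emph{Step 3: the weight.} We insert \eqref{eq:TW}. By \eqref{eq:DX}, its first term contributes at
most $-c\Lambda\int\kappa\lambda\vartheta^{-9/8}X/\Gamma$. For its second term, write $h=u+\Mb\pi$ and
split the $u$-part at a large radius. For every $\eta>0$ we obtain
\[
\int\jap z^{-7}\frac{w\,h^2}{W^2}\le\eta\,\cD[u]+C_\eta\vartheta^{-2}X .
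\]

\emph{Step 4: conclusion.} Choose $\eta$, and $\eta_0$ in Lemma~\ref{lem:comm}, so small that all
terms with $\cD$ are absorbed. The terms with $X$ that remain are
\[
\int\frac{\kappa\lambda}\Gamma\big(C\vartheta^{-5/4}-c\Lambda\vartheta^{-9/8}\big)X\dd\xi .
\]
Here $c$ and $C$ do not depend on $\Lambda$ or $B$. Take $\Lambda\ge C/c$.
\end{proof}

\section{The bootstrap}\label{sec:boot}

\begin{prop}[Data posed at $T_0$]\label{prop:boot}
For every $A\ge1$ there are $B$ and $T_*$ with the following property. Let $T_0\ge T_*$ and
$0<\eps\le1$, and let $g(T_0)\in\mathfrak D(\eps,A)$ be regular. Then the solution is global. It
satisfies \eqref{eq:B}, (H1)--(H3) and $g\ls\lambda(v)\jap y^{-K}$ on $[T_0,\infty)$.
\end{prop}

\begin{proof}
At time $T_0$ we have $|\partial^\alpha H|\ls\lambda\jap z^{p-K}$ for $|\alpha|\le N$. Also
$\int H\dd z\ge\lambda/A-C\lambda/T_0\ge\lambda/(2A)$. So \eqref{eq:B} holds near $T_0$ if $B$ is
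large. We assume \eqref{eq:B} on $[T_0,T]$, and we prove it with $B/2$.

\emph{Step 1: (H3) and (H1).} By \eqref{eq:mom} and \eqref{eq:B},
\begin{equation}\label{eq:dtm}
\|\partial_t\mm\|_{H^{N-1}(B_1(\xi))}\ls B\lambda t^{-2}.
\end{equation}
This gives (H3) for $T_0\ge B$. By Sobolev's inequality, $H$ is $O(B\lambda)$ in $C^{N-4}$. We
interpolate on unit balls with the second bound in \eqref{eq:B}, and obtain
\begin{equation}\label{eq:low}
|\partial^\alpha H|\ls B\lambda\jap z^{-2m-2p-14}\qquad(|\alpha|\le N-5=m+1).
\end{equation}
Fix $\xi$, and let $s=\vartheta-1$ and $F=H/\lambda$. Then $\partial_sF=Q(F,F)+S$ with
$S=t^{-2}(\kappa\lambda^2)^{-1}z\cdot\nabla_\xi H$. By \eqref{eq:low}, and by (E4) in the variable
$\xi$, both hypotheses on $S$ in Proposition~\ref{prop:relax} hold with
\[
\sigma=\frac{CB}{t^2\kappa\lambda},\qquad\int\sigma\dd s\le\frac{CB}{T_0}.
\]
We have $s\le\lambda\,t\kappa\log t$ and $s\le t$. Hence
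$\sigma\ls B\log t/(ts)\ls BT_0^{-1/16}s^{-15/8}$. So for $T_0$ large that proposition applies, with
$R$ depending only on $\gamma,p,A$. It gives (H1).

\emph{Step 2: the barrier and (H2).} Let $\Psi=\lambda(v)\jap z^{-K}$, so that $\cT\Psi=0$. By
Lemma~\ref{lem:super}, with $\Lambda=1$, there is $R_0\ls1$ such that
$\kappa Q(H,\Psi)\le Ct^{-2}\Psi$ for $|z|\ge R_0$. For $|z|\le R_0$ we have $H\ls\Psi$ by (H1). The
same bound holds everywhere at $t=T_0$. The maximum principle, in the variables $(y,v)$, gives
\begin{equation}\label{eq:bar}
g\ls\lambda(v)\jap y^{-K},\qquad\text{hence}\qquad H\ls\lambda\jap z^{p-K}.
\end{equation}
With (H1), this implies $|r|\ls\lambda\vartheta^{-3/2}\jap z^{(p-K)/7}$. Interpolating on unit balls
with $|r|_{10}\ls\lambda\vartheta^{-7/4}$, we get (H2), since $K-p\ge14L$.

\emph{Step 3: the energy.} At $T_0$ we have $\vartheta=1$, so \eqref{eq:w} and \eqref{eq:R} give
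$E(T_0)\le C_\Lambda$. For each $\xi$,
\[
\int_{T_0}^\infty\kappa\lambda\vartheta^{-9/8}\dd t=8 .
\]
If $C_{B,\Lambda}T_0^{-1/2}\le1$, Proposition~\ref{prop:energy} therefore yields $E\le C_\Lambda$ on
$[T_0,T]$. For $\xi\in B_1(\xi_0)$ we have $\cW\ls\lambda(\xi_0)^2\jap z^{-10}$. With \eqref{eq:R},
\[
\|\jap z^5\nabla^NH\|_{L^2(B_1(\xi_0)\times\R^3)}\le C_\Lambda\lambda(\xi_0).
\]
The lower derivatives follow by interpolation with \eqref{eq:bar}. The constants here and in
\eqref{eq:bar} do not depend on $B$. So we can fix $B$ such that \eqref{eq:B} holds with $B/2$, and
then fix $T_*$.

\emph{Step 4: continuation.} For a regular solution, the quantities in \eqref{eq:B} are continuous
in $t$, uniformly in $\xi$. By \eqref{eq:low}, $\|g\|_{2,\jap y^4}$ stays bounded. By
Lemma~\ref{lem:local}, case (b) with $\nu=0$, the solution is global.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

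\subsection{Reduction to regular data}

Given $f_0$, we mollify it at scale $1/j$, cut it off at $|x|\simeq j$, and add
$j^{-1}\lambda(v)e^{-\jap x}$. The new data are regular. For large $j$ they satisfy the hypotheses of
the relevant theorem, up to a fixed factor. The bounds proved below are uniform in $j$. With
\eqref{eq:lin}, they control $\|g^j\|_{3,\jap v^p}$ on bounded time intervals. So a subsequence
converges locally in $C^2$ to a classical solution $g$, which is unique by Lemma~\ref{lem:local}.

The bounds on $g^j(t)-g^j_\infty$ are uniform in $j$ and tend to zero as $t\to\infty$. Hence
$g^j_\infty$ also converges locally uniformly. Its fibers are Maxwellians dominated by
$C\jap y^{-10}$, so their limits are Maxwellians or zero. Zero is excluded in
Theorem~\ref{thm:main}, by (H1). Thus it suffices to prove the estimates for regular data.

\subsection{Proof of Theorem~\ref{thm:main}}

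\emph{The initial layer.} We apply Lemma~\ref{lem:tame}, case (a), with $\omega=\jap y^K\jap v^p$,
and a continuity argument. There is $A'$, depending only on $\gamma,p,A$, with the following
property. For any $T_0$, and $\eps$ small depending on $T_0$, the solution exists on $[0,T_0]$, and
there
\[
\|g\|_{N,\omega}\le A'\eps,\qquad|g-f_0|\le C_{T_0}\,\eps\lambda(v)\jap y^{-K}.
\]
The second bound follows from the first and the equation. With $A'\ge2A$ and $\eps$ small, we get
$g(T_0)\in\mathfrak D(\eps,A')$. We fix $T_0=T_*(A')$ and apply Proposition~\ref{prop:boot}. From now
on constants may depend on $B$ and $T_0$, which depend only on $\gamma,p,A$.

\emph{Proof of (i).} This follows from \eqref{eq:bar}, \eqref{eq:low} and the initial layer.

\emph{Proof of (ii).} By \eqref{eq:dtm} and Sobolev's inequality, $\mm(t,\cdot)$ has a limit
$\mm_\infty$, with $|\partial^\beta(\mm-\mm_\infty)|\ls\lambda/t$ for $|\beta|\le N-3$. Let
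$g_\infty(\cdot,v)$ be the Maxwellian with moments $\mm_\infty(v)$. With $\xi=v+y/t$ we have
\[
g(t,y,v)-g_\infty(y,v)=r(t,\xi,y)+\big(M(t,\xi,y)-g_\infty(y,v)\big).
\]
By (H1) and (H3), the bracket is $\ls\lambda(v)t^{-1}e^{-c|y|^2}$. By (H2), the first term is
$\ls\lambda(v)\vartheta(t,v)^{-3/2}\jap y^{-10}$. Finally
$\vartheta(t,v)\simeq1+\lambda(v)\tau(t)$. For $1\le t\le T_0$ the claims follow from (i).

\emph{Proof of (iii).} Integrate (ii), splitting at $\jap v^p=1+\eps\tau$. For the term $t^{-1}$ use
$t\ge1+\eps\tau$.

\emph{Proof of (iv).} By \eqref{eq:low}, $|\partial_tg|\ls\kappa\lambda(v)^2\jap y^{-4}$ for
$t\ge T_0$. With the initial layer,
\[
\|g(t,\cdot,v)-f_0(\cdot,v)\|_{L^1}\le C\lambda(v)\big(\eps+\lambda(v)\tau(t)\big).
\]
Let $C\eps\le d/4$, and consider the $v$ with $C\lambda(v)\tau(t)\le d/4$. Since $g_\infty(\cdot,v)$
is a Maxwellian, $\|(g(t)-g_\infty)(\cdot,v)\|_{L^1}\ge d\lambda(v)/2$ for these $v$. Both functions
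are $\ls\lambda(v)\jap y^{-10}$, so the $L^q_y$ norm of the difference is at least $c_d\lambda(v)$.
The $L^q_v$ norm of $\lambda$ on this set of velocities is at least
$c_d\,\eps(1+\eps\tau)^{-1+3/(pq)}$. \qed

\subsection{The endpoint $\gamma=-2$: proof of Theorem~\ref{thm:end}}

Now $\kappa=1/t$. We may assume $\theta\ge\frac12$. With $m$ and $C_*$ from
Proposition~\ref{prop:relax}, put $\delta=(1-\theta)/(3C_*)$. Fix $n\ge2m+2$ with $\delta n\ge m+3$.
Interpolation on unit balls then gives
\begin{equation}\label{eq:L1}
|G|_m\ls\|G\|_{L^1}^{1-\delta}|G|_n^\delta .
\end{equation}
Let $N=2n$ and $\nu=1/(10(N+1))$. By Lemma~\ref{lem:tame}, case (a), the solution exists on $[0,1]$,
with $\|g\|_{N,\jap y^N\jap v^p}\ls\eps$. For $t\ge1$ we use case (b), with $\omega=\jap y^4$ and
$\mu=t^\nu$. We make the bootstrap assumption
\begin{equation}\label{eq:B2}
\|g(t)\|_{2,\omega}\le\delta_0\qquad\text{on }[1,T].
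\end{equation}
Here $\delta_0$ is a constant so small that $\mathcal E\le t^{\nu/4}$ in Lemma~\ref{lem:tame}.

\emph{Step 1: slow growth.} That lemma gives
\begin{equation}\label{eq:grow}
\|g\|_{N,\omega}+\|g\|_{0,\jap y^N\jap v^p}+\|\nabla_vg\|_{0,\omega}\ls\eps t^{\nu/4}.
\end{equation}
Thus $\|Z_vg\|_{0,\omega}\ls\eps t^{-3\nu/4}$ and $\|Z_vg\|_{2,\omega}\ls\eps t^{\nu/4}$. By
interpolation,
\begin{equation}\label{eq:Zv}
\|Z_vg\|_{1,\omega}\ls\eps .
\end{equation}
Interpolating between the first two terms of \eqref{eq:grow}, we also get
\begin{equation}\label{eq:Hn}
\jap z^n|\partial^\alpha_{\xi,z}H|\ls\eps t^{1/10}\qquad(|\alpha|\le n).
\end{equation}
By \eqref{eq:mom}, $|\partial_t\mm|\ls\eps t^{-19/10}$. So $\mm$ has a limit $\mm_\infty$, with
$|\mm-\mm_\infty|\ls\eps t^{-9/10}$, and all leaves have mass $\ls\eps$.

\emph{Step 2: one leaf.} Fix $\xi$ and $t_1\le T$. Let $\rho=\int H(t_1,\xi,z)\dd z$ and
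$t_*=\rho^{-3}$. If $t_1\le t_*$, then \eqref{eq:L1} and \eqref{eq:Hn} give
$|H(t_1)|_m\ls\rho^{1-2\delta}\le\rho^\theta$.

Suppose that $t_1>t_*$. On $[t_*,t_1]$ the mass of the leaf differs from $\rho$ by at most
$C\eps\rho^{27/10}\le\rho/2$. As before, $|H(t_*)|_m\ls\rho^{1-2\delta}$. Let $F=H/\rho$ and
$s=\rho\log(t/t_*)$. Then
\[
\partial_sF=Q(F,F)+S,\qquad S=\rho^{-2}t^{-1}z\cdot\nabla_\xi H .
\]
By \eqref{eq:Hn}, by (E4) in $\xi$, and by $\rho\ls\eps$, both hypotheses on $S$ in
Proposition~\ref{prop:relax} hold with
\[
\sigma=C\eps\rho^{-2}t^{-9/10}=C\eps\rho^{7/10}e^{-9s/(10\rho)}\le\rho^{1/2}e^{-2s}.
\]
Take $R=\rho^{-3\delta}$, so that $R^{-C_*}=\rho^{1-\theta}\ge\rho^{1/2}$. For $\eps$ small the
proposition applies. In both cases we conclude that
\begin{equation}\label{eq:leafend}
|H(t_1)|_{10}\ls\rho^\theta,\qquad\text{and, if }t_1>t_*,\quad
|r(t_1)|_{10}\le\rho^\theta\big(1+\rho\log(t_1/t_*)\big)^{-7/4}.
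\end{equation}
If $t_1>t_*$, the parameters of $M/\rho$ are moreover bounded, in the sense of that proposition, by
$\rho^{-1}$.

\emph{Step 3: global existence.} We have $\nabla_y=\nabla_z+(\mu/t)Z_v$ and $\mu\le t$. So
\eqref{eq:Zv} and \eqref{eq:leafend} give $\|g\|_{2,\omega}\ls\eps^\theta$. For $\eps$ small this
improves \eqref{eq:B2}. By Lemma~\ref{lem:local}, the solution is global.

\emph{Step 4: uniform convergence.} Let $\rho_\infty(\xi)$ be the mass in $\mm_\infty(\xi)$. If
$\rho_\infty(\xi)>0$, then by Step~2 the leaf converges to the Maxwellian $g_\infty(\cdot,\xi)$ with
moments $\mm_\infty(\xi)$. Otherwise it converges to $g_\infty(\cdot,\xi):=0$. In both cases
$|g_\infty(\cdot,\xi)|_{10}\ls\rho_\infty^\theta$.

Put $e(t)=\eps/(1+\eps\log t)$, and let $\rho$ be the mass of the leaf at time $t$. If
$\rho\log t\le1$, then $\rho+\rho_\infty\ls e(t)$, so $H$ and $g_\infty$ are both $\ls e(t)^\theta$.
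If $\rho\log t>1$, then $\log t\gtrsim1/\eps$ and $t_*\le(\log t)^3\le t^{1/2}$. By Step~2,
\[
|r|\ls\rho^\theta(\rho\log t)^{-\theta}\ls e(t)^\theta,\qquad
|M-g_\infty(\cdot,\xi)|\ls\rho^{-C}t^{-9/10}\ls e(t).
\]
Finally, \eqref{eq:Hn} gives $g(t,y,v)=H(t,v+y/t,y)=H(t,v,y)+O(\eps t^{-9/10})$. This proves the
$L^\infty$ bound.

\emph{Step 5: convergence in $L^1$.} This step applies directly to the limit solution of
Section~7.1. By \eqref{eq:grow}, $\iint|z|H\ls\eps t^{1/10}$. We test the mass equation in
\eqref{eq:mom} with a cutoff at $|\xi|\simeq\ell$ and integrate over $[1,\infty)$. The flux
contributes $O(1/\ell)$. Letting $\ell\to\infty$, we find $\iint g_\infty=\iint g(1)=\iint g(t)$ for
all $t$. Since $g(t)\to g_\infty$ pointwise, Scheff\'e's lemma gives convergence in $L^1$. \qed

\end{document}
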